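\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[noline,ruled,linesnumbered,noend]{algorithm2e}
\DontPrintSemicolon
\SetAlgorithmName{Strategy}{Strategy}{List of strategies}
\setlist[enumerate]{label=\textup{(\roman*)},noitemsep,leftmargin=*}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\let\leq\leqslant
\let\geq\geqslant
\let\epsilon\varepsilon
\newcommand{\F}{\mathbb{F}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\set}[1]{\{#1\}}
\DeclareMathOperator{\Enc}{Enc}

\begin{document}

\title[On-line coloring of triangle-free graphs]{An almost linear lower bound for on-line coloring of triangle-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of colors needed to color $n$-vertex triangle-free graphs on-line was known only to lie between $\Omega(\sqrt n)$ and $O(n\log\log n/\log n)$.
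We prove that every deterministic algorithm needs $n^{1-o(1)}$ colors.
It follows that the smallest triangle-free $d$-degenerate graph with chromatic number $d+1$ has $\exp(d^{1+o(1)})$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{on-line coloring algorithm} is shown the vertices of a graph one at a time, each with its edges to the earlier vertices.
It has to color the new vertex at once and for good, avoiding the colors of its neighbors.
We think of the graph as being built by an adversary who sees every decision of the algorithm.
Unless we say otherwise, algorithms are deterministic.
They may know the number $n$ of vertices, and their running time is not restricted.

How much does it help the algorithm if short odd cycles are forbidden?
Lov\'asz, Saks and Trotter~\cite{LST} color bipartite graphs with $O(\log n)$ colors.
Yoneda and Yoneda~\cite{YY} showed that $O(n^\epsilon)$ colors suffice once the odd girth is large in terms of $\epsilon$.
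Kierstead~\cite{Kie} showed that $O(\sqrt n)$ colors suffice when there are no cycles of length $3$ or $5$.

Much less is known when only triangles are forbidden.
Let $g(n)$ be the least number of colors with which some on-line algorithm colors all triangle-free graphs on $n$ vertices.
Off-line, the answer is $\Theta(\sqrt{n/\log n})$ (see~\cite{AKS,Kim}).
A well-known strategy for the adversary gives $g(n)=\Omega(\sqrt n)$ (see~\cite{DKV,KieS}).
The method of~\cite{LST} gives $g(n)=O(n/\log\log n)$.
Recently Brada\v{c}, Fox, Steiner, Sudakov and Zhang~\cite{BFSSZ} improved this to $O(n\log\log n/\log n)$.
For $K_r$-free graphs the known bounds are $\Omega(n^{1-1/(r-1)})$, see~\cite{BFSSZ}, and $O(n(\log\log n/\log n)^{1/(r-2)})$, due to Kawarabayashi, Yoneda and Yoneda~\cite{KYY}.
Finally, Faghfoor Maghrebi~\cite{FM} forces $n^{1/O(\log^*n)}$ colors on triangle-free graphs that are also $3$-colorable.

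There is a reason why $\sqrt n$ is hard to pass.
Consider the following randomized algorithm, in the spirit of Vishwanathan~\cite{Vis}.
Mark each vertex with probability $\sqrt{(\ln n)/n}$, reserve one color for the later neighbors of each marked vertex, and color the remaining vertices greedily from a separate palette.
On a triangle-free input fixed in advance, with probability at least $1-1/n$ each remaining vertex has at most $2\sqrt{n\ln n}$ earlier neighbors.
So the expected number of colors is $O(\sqrt{n\log n})$, and any substantially better lower bound must exploit determinism.

We show that the exponent of $g(n)$ is nevertheless $1$.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ and all sufficiently large $n$, every on-line algorithm can be forced to use at least $n^{1-\epsilon}$ colors on a triangle-free graph with $n$ vertices and chromatic number at most $n^\epsilon$.
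In particular, $g(n)=n^{1-o(1)}$.
\end{theorem}

This also determines the exponent for $K_r$-free graphs, for every $r\geq3$.
It separates deterministic from randomized algorithms on triangle-free graphs by a factor of $n^{1/2-o(1)}$.
For comparison, the competitive ratios on general graphs were separated in~\cite{KYY} by an almost logarithmic factor.

Fox asked for the least order $f(d)$ of a triangle-free $d$-degenerate graph with chromatic number $d+1$.
The bounds $e^{\Omega(d)}\leq f(d)\leq e^{O(d^2\log d)}$ are proved in~\cite{BFSSZ}, the upper one by a reduction to on-line coloring.
The same reduction now gives the following.

\begin{corollary}\label{cor:deg}
$f(d)=\exp(d^{1+o(1)})$.
\end{corollary}

Our way of blocking colors resembles the idea of a mixed color, as used by Micek and Wiechert~\cite{MW} and earlier by Broersma, Capponi and Paulusma~\cite{BCP}.
A color is mixed if it appears on both sides of a connected bipartite graph.
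A vertex universal to either side then cannot receive it.
In the forcing argument of~\cite{MW}, the adversary decides on which side a vertex lies only after seeing its color.
Our argument uses many partitions, each with about $n^\epsilon$ sides.
A vertex is given a partition and a side after it has been colored, and all its later neighbors must lie on that side.
This rules out triangles.
Once a color has been given all the sides of a partition, we can block it no matter on which side the next vertex lies.

The difficulty is that each partition is itself a good coloring, which the algorithm could follow.
So we must detect the partitions that it follows and discard them, in such a way that it cannot keep imitating them.
For this we borrow from the theory of proof systems.
Our transcripts come from the sum-check protocol~\cite{LFKN}, in a form close to the protocols for the index problem in~\cite{CCMTV}.
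Turning inconsistent answers into edges goes back to~\cite{FGLSS} and, for colorings, to~\cite{FK}.
Our cards are a variant of the long code~\cite{BGS}, and sharing random functions among many of them follows the amortized tests of~\cite{Has,ST}.
We use two theorems as black boxes, one of Dinur~\cite{Din} and one of Moshkovitz and Raz~\cite{MR}.

\section{Forcing structure}

In this section we attach certain objects, called cards, to the vertices.
Only vertices with clashing cards will be adjacent.
We write $[k]=\set{1,\ldots,k}$ and $\log=\log_2$, and $n$ is always large in terms of all constants.

Let $w\geq2$ be a constant, let $m=\lceil n^{2/w}\rceil$, and let $\F$ be a prime field with $n^2<|\F|\leq2n^2$.
The elements $z=(z_1,\ldots,z_w)$ of $Z=[m]^w$ are called \emph{indices}.
They will name our partitions.
A \emph{transcript} is a sequence $\sigma=(z,y_1,\ldots,y_w)$ with $z\in Z$ and $y_i\in\F^m$.
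Its \emph{$i$-prefix} is $\sigma^{(i)}=(z,y_1,\ldots,y_i)$.
A \emph{statement} is a sequence $x=(r_1,\ldots,r_{w-1},y)$ of vectors in $\F^m$.
We say that $\sigma$ is \emph{valid} for $x$ if
\[
y_1(z_1)=0,\qquad y_{i+1}(z_{i+1})=\langle r_i,y_i\rangle\ \text{ for }1\leq i<w,\qquad y_w=y.
\]
Statements and prefixes are written as binary strings of a common length $N=O(m\log n)$.

We need to read transcripts locally.
The first tool is the existence of assignment testers of polynomial size.

\begin{theorem}[Dinur~\cite{Din}]\label{thm:dinur}
There are absolute constants $q$ and $\gamma>0$ with the following property.
For every satisfiable Boolean circuit of size $S$ there is a list of $S^{O(1)}$ tests, each reading $q$ bits of a string $(X,\Pi)$ of length $S^{O(1)}$, where $X$ is an input of the circuit, such that:
\begin{enumerate}
\item if $X$ is accepted, then $(X,\Pi)$ passes all the tests for some $\Pi$;
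\item if $X$ has relative Hamming distance at least $\zeta$ from every accepted input, then for every $\Pi$ at least a $\gamma\zeta$ fraction of the tests fail.
\end{enumerate}
\end{theorem}

The second tool is the construction of bipartite locally decode/reject codes.
We state it for constant parameters only, and with a quadratic bound in place of the almost linear size.
What matters to us is that this exponent is absolute and that $\ell_0$ does not depend on $k$.

\begin{theorem}[Moshkovitz and Raz~\cite{MR}]\label{thm:mr}
For every $\delta>0$ there is an integer $\ell_0\geq1$ such that the following holds for every $k$ and all sufficiently large $M$.
Given $k$-tuples $\tau_1,\ldots,\tau_Q\in[M]^k$, there are a bipartite multigraph with parts $U,W$ and at most $(M+Q)^2$ edges, and alphabets $\Sigma,\Sigma'$ of size bounded in terms of $k$ and $\delta$.
Each edge $e$ carries one of the tuples, denoted $\tau_e$, and maps $\pi_e\colon\Sigma\to\Sigma'$ and $\rho_e\colon\Sigma\to\set{0,1}^k$.
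Each of the $Q$ tuples is carried by equally many edges, and:
\begin{enumerate}
\item for every $Y\in\set{0,1}^M$ there are $\alpha\colon U\to\Sigma$ and $\beta\colon W\to\Sigma'$ such that $\pi_e(\alpha(a))=\beta(b)$ and $\rho_e(\alpha(a))=Y|_{\tau_e}$ for all edges $e=ab$;
\item for every $\beta\colon W\to\Sigma'$ there is a list of at most $\ell_0$ strings in $\set{0,1}^M$ such that, for every $\alpha\colon U\to\Sigma$, at most a $\delta$ fraction of the edges $e=ab$ satisfy both $\pi_e(\alpha(a))=\beta(b)$ and $\rho_e(\alpha(a))\neq Y|_{\tau_e}$ for all listed $Y$.
\end{enumerate}
\end{theorem}

We combine them in the next claim.
In it, $\kappa_e$ serves as a short fingerprint, and we abbreviate $\kappa_e[\sigma]=(\kappa_e(\sigma^{(0)}),\ldots,\kappa_e(\sigma^{(w-1)}))$.

\begin{claim}\label{claim:code}
There is an absolute integer constant $C\geq1$ such that the following holds for all constants $w\geq2$ and $0<\eta<1$.
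There are a constant $\ell$, sets $\Sigma,\Sigma',\Gamma$ of size bounded independently of $n$, a bipartite multigraph with parts $U,W$ where $|U|\leq N^C$, maps $\pi_e\colon\Sigma\to\Sigma'$ and $\kappa_e\colon\set{0,1}^N\to\Gamma$ for each edge $e$, and a partial map $\rho_{e,x}$ from $\Sigma$ to $\Gamma^w$ for each edge $e$ and statement $x$, with the following properties.
\begin{enumerate}
\item Two distinct strings have the same image under $\kappa_e$ for at most an $\eta/\ell^2$ fraction of the edges $e$.
\item If $\sigma$ is valid for $x$, then there are $\alpha\colon U\to\Sigma$ and $\beta\colon W\to\Sigma'$ such that $\pi_e(\alpha(a))=\beta(b)$ and $\rho_{e,x}(\alpha(a))=\kappa_e[\sigma]$ for all edges $e=ab$.
\item For every $x$ and all probability distributions $(\lambda_a)_{a\in U}$ on $\Sigma$, there is a list $\calL$ of at most $\ell$ transcripts valid for $x$ with this property.
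Let $e=ab$ be a uniformly random edge, let $\alpha$ be drawn from $\lambda_a$, and let $\beta'$ be any random element of $\Sigma'$ that is independent of $(e,\alpha)$ given $b$.
Then
\[
\Pr\bigl[\pi_e(\alpha)=\beta',\ \rho_{e,x}(\alpha)\text{ is defined},\ \rho_{e,x}(\alpha)\notin\set{\kappa_e[\sigma]\mid\sigma\in\calL}\bigr]\leq\eta.
\]
\end{enumerate}
\end{claim}

\begin{proof}
Put $T=\lceil4/\eta\rceil$ and $\delta=\eta/(4T)$.
Take $\ell_0$ from Theorem~\ref{thm:mr}, and put
\[
\ell=T\ell_0,\qquad k_1=\Bigl\lceil\frac{8\ell^2}{\eta}\Bigr\rceil,\qquad \zeta=\frac{\eta}{8\ell k_1(w+1)},\qquad k_2=\Bigl\lceil\frac{4\ell}{\gamma\zeta\eta}\Bigr\rceil.
\]
Fix a linear code $\Enc\colon\set{0,1}^N\to\set{0,1}^{N_1}$ with $N_1=O(N)$ and relative distance at least $1/4$.
For $\sigma$ valid for $x$ let
\[
X(x,\sigma)=\bigl(\Enc(x),\Enc(\sigma^{(0)}),\ldots,\Enc(\sigma^{(w-1)})\bigr).
\]
Note that $y_w$ can be read from $x$.
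One circuit of size $N^{O(1)}$ recognizes the set of all these strings.
The exponent is absolute, since $n$ is large in terms of $w$.
Theorem~\ref{thm:dinur} gives $N_2=N^{O(1)}$ tests for this circuit.

Take a prime $p$ between $\max(N_1,N_2)$ and twice that number.
For a \emph{seed} $(\xi,\xi')\in\F_p^2$, regard $\xi_i=\xi+i\xi'$ as an integer in $[0,p)$.
The seed selects the positions $\xi_i\bmod N_1$ for $i\in[k_1]$ and the tests $\xi_i\bmod N_2$ for $i\in[k_2]$.
For a random seed the $\xi_i$ are pairwise independent, and the probability of each residue is within a factor of $2$ of uniform.
By Chebyshev's inequality, a set of positions of density $\omega$ is missed with probability at most $2/(\omega k_1)$, and a set of tests of density $\omega$ with probability at most $2/(\omega k_2)$.

The tuple of a seed consists of the selected positions in each of the $w+1$ parts of $X$, together with the places read by the selected tests.
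Apply Theorem~\ref{thm:mr} to these $p^2$ tuples, with $k=(w+1)k_1+qk_2$, and delete isolated vertices.
Then $|U|\leq N^C$ for an absolute $C$, and a random edge $e$ has a uniformly random seed.
Let $\Gamma=\set{0,1}^{k_1}$, and let $\kappa_e$ map a string to the bits of its codeword at the selected positions.
Call a $k$-bit answer \emph{accepted} if it passes the selected tests and its bits from the first part equal $\kappa_e(x)$.
Its \emph{output} consists of its bits from the other $w$ parts.
Let $\rho_{e,x}(\alpha)$ be the output of $\rho_e(\alpha)$ if this answer is accepted, and let it be undefined otherwise.
Now (i) holds as $8/k_1\leq\eta/\ell^2$, and (ii) follows from part (i) of the two theorems.

For (iii), first consider a single string $Y=(X,\Pi)$.
If $X$ is within relative distance $\zeta$ of some $X(x',\sigma)$, fix one such pair, and if $x'=x$, associate $\sigma$ with $Y$.
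Say that $Y$ \emph{deceives} $e$ if $Y|_{\tau_e}$ is accepted but its output is not $\kappa_e[\sigma]$ for an associated $\sigma$.
We claim that $Y$ deceives at most an $\eta/(2\ell)$ fraction of the edges.
If there is no such pair $(x',\sigma)$, the selected tests all pass with probability at most $2/(\gamma\zeta k_2)\leq\eta/(2\ell)$.
Otherwise, the selected positions meet a difference between $X$ and $X(x',\sigma)$ with probability at most $2k_1(w+1)\zeta=\eta/(4\ell)$.
If they do not, then deceiving $e$ requires $x'\neq x$ and $\kappa_e(x')=\kappa_e(x)$.
This has probability at most $\eta/\ell^2\leq\eta/(4\ell)$, as needed.

Call $\beta\in\Sigma'$ \emph{popular} at $b$ if $\Pr[\pi_e(\alpha)=\beta\mid b]\geq1/T$.
By conditional independence, the probability that $\pi_e(\alpha)=\beta'$ and this label is not popular at $b$ is at most $1/T\leq\eta/4$.
Choose $T$ maps $W\to\Sigma'$ that together take every popular label at every $b$.
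Theorem~\ref{thm:mr}(ii) gives at most $\ell$ strings $Y$ for them in total.
Let $\calL$ consist of the associated transcripts.
We may generate $\alpha$ by drawing labels for all of $U$ before choosing $e$.
Hence the probability that $\pi_e(\alpha)$ is popular at $b$ while $\rho_e(\alpha)$ differs from all the $Y|_{\tau_e}$ is at most $T\delta=\eta/4$.
In every other case of the event in (iii), one of the strings deceives $e$, and this has probability at most $\eta/2$.
\end{proof}

We now fix the parameters.
Let $1/\epsilon\geq10$ be an integer, and put
\[
w=\frac{2C}{\epsilon},\qquad L=\frac{4(w+2)}{\epsilon^2},\qquad h=L^w,\qquad \eta=\frac{2^{-\epsilon hL^2}}{3wh^2L^2},\qquad \nu=\Bigl\lceil\frac{4\log n}{\epsilon hL^2}\Bigr\rceil.
\]
All of them except $\nu$ are constants, and $\epsilon h$ is an integer.
We fix the objects of Claim~\ref{claim:code} for these $w$ and $\eta$, and assume that $n=R^h$ for an integer $R$.

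For $j\in[h+1]$, cut the sequence of $n$ vertices into consecutive \emph{blocks of level $j$}, each with $R^{h+1-j}$ vertices.
Thus a vertex $v$ lies in blocks $B_1\supset\cdots\supset B_{h+1}=\set{v}$, and each block of level at most $h$ has $R$ children.
The levels themselves are also grouped.
For $0\leq i\leq w$, cut $[h]$ into consecutive \emph{$i$-intervals} of length $L^{w-i}$.

The adversary keeps a growing set of \emph{recorded} transcripts.
An index is recorded if it is the first entry of a recorded transcript.
In this section we only need that fewer than $n^2$ transcripts are ever recorded.
In particular, some index is never recorded.

When a block $B$ of level $j\leq h$ begins, it is given vectors $r_1,\ldots,r_{w-1}\in\F^m$ and functions $f_1,\ldots,f_w$, where $f_i$ is an $\F$-valued function of $(z_i,\ldots,z_w)$.
Blocks that begin together are handled from the largest to the smallest.
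Write
\[
y_i^*(z)=f_i(\,\cdot\,,z_{i+1},\ldots,z_w)\in\F^m.
\]
For $i=1,\ldots,w$ in turn we do the following.
If $j$ is not the first level of its $i$-interval, then $B$ inherits $f_i$, and $r_{i-1}$ if $i>1$, from its parent.
Otherwise $f_i$ is \emph{set} anew.
For $i=1$, it is the indicator function of the currently recorded indices.
For $i>1$, we choose $r_{i-1}$ so that
\begin{equation}\label{eq:separate}
y_{i-1}\neq y_{i-1}^*(z)\quad\Longrightarrow\quad\langle r_{i-1},y_{i-1}\rangle\neq\langle r_{i-1},y^*_{i-1}(z)\rangle
\end{equation}
for all currently recorded $(z,y_1,\ldots,y_w)$, and put $f_i(z_i,\ldots,z_w)=\langle r_{i-1},y^*_{i-1}(z)\rangle$.
Such a vector exists because fewer than $|\F|$ hyperplanes cannot cover $\F^m$.

The statement of $B$ is $x_B=(r_1,\ldots,r_{w-1},f_w)$.
If $z$ is unrecorded when $B$ begins, then $f_1(z)=0$, so the transcript
\[
\sigma_B(z)=(z,y_1^*(z),\ldots,y_w^*(z))
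\]
is valid for $x_B$.
Along a chain of nested blocks $B_j$, its $i$-prefix stays the same while $j$ runs through an $i$-interval.
The next claim says that recorded transcripts cannot be that stable.

\begin{claim}\label{claim:prefixes}
Let $B_1\supset\cdots\supset B_{h+1}$ be the blocks of a vertex and let $J\subseteq[h]$.
For $j\in J$, let $\sigma_j$ be a transcript that is valid for $x_{B_j}$ and was recorded before $B_{j+1}$ began.
For an $i$-interval $I$ with $i<w$, let $D_I$ be the number of distinct prefixes $\sigma_j^{(i)}$ with $j\in J\cap I$.
Then, summing over all these intervals,
\[
\sum_I|I|\,D_I\geq L|J|.
\]
\end{claim}

\begin{proof}
Fix $j\in J$ and let $\sigma_j=(z,y_1,\ldots,y_w)$.
We first find $i\in\set{0,\ldots,w-1}$ such that no transcript with prefix $\sigma_j^{(i)}$ had been recorded when the function $f_{i+1}$ of $B_j$ was set.
Suppose there is no such $i$.
The case $i=0$ gives $f_1(z)=1$, while $y_1(z_1)=0$.
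So $y_1\neq y_1^*(z)$.
If $y_i\neq y_i^*(z)$ and $i<w$, then~\eqref{eq:separate} gives
\[
y_{i+1}(z_{i+1})=\langle r_i,y_i\rangle\neq\langle r_i,y_i^*(z)\rangle=f_{i+1}(z_{i+1},\ldots,z_w),
\]
so $y_{i+1}\neq y^*_{i+1}(z)$.
We arrive at $y_w\neq f_w$, which contradicts validity.

For each $j\in J$ take such an $i$ and mark the $(i+1)$-interval containing $j$, with $j$ as a witness.
Let $I'$ and $I''$ be marked $(i+1)$-intervals in one $i$-interval $I$, with $I'$ before $I''$, and let $j'$ and $j''$ be their witnesses.
The function $f_{i+1}$ of $B_{j''}$ was set when $B_{\min I''}$ began.
Since $\min I''\geq j'+1$, the transcript $\sigma_{j'}$ had been recorded by then.
Hence $\sigma_{j'}^{(i)}\neq\sigma_{j''}^{(i)}$.
So $D_I$ is at least the number of marked $(i+1)$-intervals in $I$.
Each of them has length $|I|/L$, and the marked intervals together cover $J$.
\end{proof}

A \emph{slot} is a triple $(B,s,d)$, where $B$ is a block of level at most $h$, $s\in[\nu]$ and $d\in[L]$.
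A \emph{table} is a slot together with an element $a\in U$.
Put
\[
\Delta=\set{0,1}^L\times\prod_{i=0}^{w-1}\set{0,1}^{L^{w-i}}.
\]
A \emph{card} consists of a table and a pair of functions $(\varphi,\mu)$ defined on a common nonempty subset of $\Sigma$, with values in $\Delta$ and $\set{-1,1}$, respectively.
Two cards \emph{clash} if they have the same table and there is no $\alpha$ in both domains at which they take the same pair of values.
A card does not clash with itself.
The number of cards that belong to one block is at most
\[
P=\nu L\,|U|\,(2|\Delta|+1)^{|\Sigma|}\leq n^{\epsilon+o(1)}.
\]

\begin{claim}\label{claim:label}
Let $\calF$ be a family of cards of one table, no two of which clash.
Then there is a probability distribution $\lambda$ on $\Sigma\times\Delta$ such that, for every $\varphi$ and a uniformly random $\mu$ on its domain,
\[
\Pr[(\varphi,\mu)\in\calF]\leq\lambda\bigl(\set{(\alpha,\tau)\mid\varphi(\alpha)=\tau}\bigr).
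\]
\end{claim}

\begin{proof}
Let $X$ be the set of all $\xi\in\set{-1,1}^{\Sigma\times\Delta}$ for which some $(\varphi,\mu)\in\calF$ satisfies $\xi(\alpha,\varphi(\alpha))=\mu(\alpha)$ on its whole domain.
If $\xi$ and $-\xi$ were both in $X$, the two witnessing cards would clash.
So the odd function $G(\xi)=1_X(\xi)-1_X(-\xi)$ equals $1$ on $X$.
Its Fourier coefficients satisfy $\widehat G(\emptyset)=0$ and $\sum_T\widehat G(T)^2\leq1$.
Define $\lambda$ by placing mass $\widehat G(T)^2$ on one element of each nonempty $T\subseteq\Sigma\times\Delta$, and the remaining mass anywhere.

Let $S$ be the graph of $\varphi$.
For a uniformly random $\xi$, the restriction $\xi|_S$ describes a uniformly random $\mu$, and $\mathbb E[G\mid\xi|_S]=1$ whenever $(\varphi,\mu)\in\calF$.
Therefore
\[
\Pr[(\varphi,\mu)\in\calF]\leq\mathbb E\bigl[\mathbb E[G\mid\xi|_S]^2\bigr]=\sum_{T\subseteq S}\widehat G(T)^2\leq\lambda(S).\qedhere
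\]
\end{proof}

Consider a family of cards of one slot $(B,s,d)$, no two of which clash.
Claim~\ref{claim:label} gives a distribution for each $a\in U$.
Apply Claim~\ref{claim:code}(iii) to $x_B$ and the marginals of these distributions on $\Sigma$.
We fix these choices once and for all, and call the result the \emph{list} of the family.

A vertex $v$ with blocks $B_1\supset\cdots\supset B_{h+1}$ is \emph{dealt} one card in each slot of $B_1,\ldots,B_h$.
This is done in $\nu$ independent \emph{trials}.
In trial $s$ we choose $b\in W$ with probability proportional to its degree, and then independent uniformly random edges $e_d=a_db$ at $b$, for $d\in[L]$.
Each $e_d$ is thus a uniformly random edge.
Independently, we choose uniformly random functions
\[
H_j\colon\Sigma'\to\set{0,1}^L,\qquad H_{I,d}\colon\Gamma\to\set{0,1}^{|I|},\qquad\mu_{j,d}\colon\Sigma\to\set{-1,1}
\]
for all $j\in[h]$, $d\in[L]$ and all $i$-intervals $I$ with $i<w$.
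Let $I_i$ be the $i$-interval containing $j$.
Whenever $\rho_{e_d,x_{B_j}}(\alpha)=(\gamma_0,\ldots,\gamma_{w-1})$ is defined, put
\[
\varphi_{j,d}(\alpha)=\bigl(H_j(\pi_{e_d}(\alpha)),H_{I_0,d}(\gamma_0),\ldots,H_{I_{w-1},d}(\gamma_{w-1})\bigr).
\]
The domain of $\varphi_{j,d}$ is nonempty by Claim~\ref{claim:code}(ii), as some index is unrecorded.
The card of $v$ in the slot $(B_j,s,d)$ is given by $a_d$, the function $\varphi_{j,d}$, and the restriction of $\mu_{j,d}$ to its domain.

Because the random functions are shared among the cards, every unrecorded index splits the vertices into few sides with no clashes inside a side.

\begin{claim}\label{claim:sides}
There is a fixed set $\Theta$ of size $t=O(n^\epsilon)$ with the following property.
When $v$ is dealt its cards, we can assign to it a \emph{side} $\chi_z(v)\in\Theta$ for every currently unrecorded index $z$, so that $\chi_z(v)\neq\chi_z(v')$ whenever both are defined and $v,v'$ hold clashing cards.
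\end{claim}

\begin{proof}
For each block $B$ and each $z$ unrecorded at its beginning, fix labelings $\alpha_{B,z}$ and $\beta_{B,z}$ given by Claim~\ref{claim:code}(ii) for $x_B$ and $\sigma_B(z)$.
Let $\chi_z(v)$ list the following values for each trial:
\begin{enumerate}
\item $H_j(\beta_{B_j,z}(b))$ for all $j$;
\item $H_{I,d}(\kappa_{e_d}(\sigma_{B_j}(z)^{(i)}))$ for all $d$ and all $i$-intervals $I$ with $i<w$, where the choice of $j\in I$ does not matter;
\item $\mu_{j,d}(\alpha_{B_j,z}(a_d))$ for all $j$ and $d$.
\end{enumerate}
These are $hL+whL+hL$ bits per trial.
So $t=2^{(w+2)hL\nu}=O(n^\epsilon)$, by the choice of $L$ and $\nu$.

If $v$ holds a card of the table $(B,s,d,a)$, then $\alpha_{B,z}(a)$ lies in its domain.
The values of the card at this point appear in $\chi_z(v)$, at coordinates that depend only on the slot.
Two clashing cards take different values at this point, which proves the claim.
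\end{proof}

\section{The proof}

We fix an on-line algorithm and play a randomized strategy against it.
Put
\[
\Lambda=2^hn^\epsilon(L\nu/\eta)^h\,hP,\qquad K=\lceil12\ell\Lambda hL\nu\ln n\rceil,\qquad K'=\lceil5Kt\ln n\rceil.
\]
Then $\Lambda,K\leq n^{2\epsilon+o(1)}$ and $K'\leq n^{3\epsilon+o(1)}$.
As $|Z|\geq n^2$, we can fix pairwise disjoint sets $Z_1,\ldots,Z_n\subseteq Z$ of size $K$.

The adversary sorts the colored vertices into monochromatic \emph{classes}, numbered in the order of their creation.
Class $c$ is \emph{closed} if all the indices in $Z_c$ are recorded, and \emph{open} otherwise.
Each vertex of class $c$ gets a \emph{tag} from $Z_c\times\Theta$.
A card is \emph{mixed} in $c$ if every tag in $Z_c\times\Theta$ appears on some vertex of $c$ that holds this card.

\begin{algorithm}[ht]
\caption{Presenting the next vertex $v$}\label{strategy}
give statements to the blocks that begin with $v$, and deal the cards of $v$\;
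present $v$, joining it to an earlier vertex $u$ with tag $(z,\theta)$ if and only if $u$ and $v$ hold clashing cards, $z$ is unrecorded, and $\chi_z(v)=\theta$\;
let the algorithm color $v$\;
put $v$ into the open class of its color, or into a new class if there is none, and call this class $c$\;
give $v$ a uniformly random tag from $Z_c\times\Theta$\;
for each card that has just become mixed in $c$, take all the cards of its slot that are mixed in $c$, and record the list of this family\;
\end{algorithm}

At most $nhL\nu\ell<n^2$ transcripts are recorded, as promised.
The second part of the next claim shows that the list in the last line is always defined.

\begin{claim}\label{claim:legal}
The graph presented by Strategy~\ref{strategy} is triangle-free and $t$-colorable.
Moreover, two cards mixed in the same class never clash.
\end{claim}

\begin{proof}
Let $u$ have tag $(z,\theta)$.
All later neighbors $v$ of $u$ satisfy $\chi_z(v)=\theta$.
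By Claim~\ref{claim:sides} no two of them hold clashing cards, so no two are adjacent.
Thus $u$ is not the earliest vertex of a triangle.
For an index $z$ that is never recorded, $\chi_z$ is a proper coloring with $t$ colors.

Suppose that two clashing cards become mixed in $c$.
They are distinct cards of one slot, so no vertex holds both.
Hence one of them is already mixed before the arrival of the vertex $v$ that makes the other one mixed.
Since $v$ joins the existing class $c$, some $z\in Z_c$ is unrecorded when $v$ is presented.
Some vertex $u$ of $c$ holds the first card and has tag $(z,\chi_z(v))$.
Then $u$ and $v$ are adjacent and have the same color, a contradiction.
\end{proof}

Consider the moment just before a vertex $v$, with blocks $B_1\supset\cdots\supset B_{h+1}$, is dealt its cards.
We condition on everything that has happened so far.
Fix $c\in[n]$; a class that does not exist yet has no mixed cards.
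A card of $B_j$ is \emph{old} if it was mixed in $c$ when $B_{j+1}$ began, and \emph{recent} if it has become mixed in $c$ since then.
Level $j\in[h]$ is \emph{calm} for $c$ and $v$ if, in each slot of $B_j$, the probability that $v$ is dealt a recent card is at most $\eta$.

\begin{claim}\label{claim:escape}
Let $J$ be a set of $\epsilon h$ levels that are calm for $c$ and $v$.
The probability that all the cards dealt to $v$ at the levels in $J$ are already mixed in $c$ is at most $n^{-3}$.
\end{claim}

\begin{proof}
Consider one trial $s$.
It produces a recent card at a level in $J$ with probability at most $hL\eta$.
We bound the probability that all its cards at these levels are old.
We may assume that each slot $(B_j,s,d)$ with $j\in J$ has an old card, as otherwise this probability is zero.
Let $\calL_{j,d}$ be the list of the family of old cards in this slot, and let $\lambda_{j,d,a}$, for $a\in U$, be the distributions used to define it.
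This list was recorded when the last of these cards became mixed, so before $B_{j+1}$ began.

Given the edges $e_1,\ldots,e_L$, draw $(\alpha_{j,d},\tau_{j,d})$ from $\lambda_{j,d,a_d}$ for all $j\in J$ and $d\in[L]$.
These draws are independent of each other and of the functions $H_j$ and $H_{I,d}$.
The functions $\mu_{j,d}$ are independent as well.
So we may condition on the edges and the functions $H_j,H_{I,d}$, and apply Claim~\ref{claim:label} to each slot.
It follows that the probability that all the cards are old is at most the probability that
\begin{equation}\label{eq:match}
\varphi_{j,d}(\alpha_{j,d})=\tau_{j,d}\qquad\text{for all }j\in J,\ d\in[L].
\end{equation}

Put $\beta_{j,d}=\pi_{e_d}(\alpha_{j,d})$, and let $J_d$ be the set of all $j\in J$ such that $\beta_{j,d}=\beta_{j,d'}$ for some $d'\neq d$.
We exclude two events.
\begin{enumerate}
\item For some $d$ and some $j\in J_d$, the value $\rho_{e_d,x_{B_j}}(\alpha_{j,d})$ is defined but differs from $\kappa_{e_d}[\sigma]$ for all $\sigma\in\calL_{j,d}$.
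\item For some $d$ and some $i<w$, the map $\kappa_{e_d}$ takes the same value on two distinct $i$-prefixes of transcripts in $\bigcup_{j\in J}\calL_{j,d}$.
\end{enumerate}
For $d'\neq d$, the label $\beta_{j,d'}$ is independent of $(e_d,\alpha_{j,d})$ given $b$.
So the first event has probability at most $hL^2\eta$ by Claim~\ref{claim:code}(iii).
The second has probability at most $Lw(h\ell)^2\eta/\ell^2=wh^2L\eta$ by Claim~\ref{claim:code}(i).

Fix edges and pairs $(\alpha_{j,d},\tau_{j,d})$ for which neither event occurs.
The functions $H_j$ and $H_{I,d}$ are still independent and uniform.
We may assume that each $\alpha_{j,d}$ is in the domain of $\rho_{e_d,x_{B_j}}$, since otherwise~\eqref{eq:match} fails.
Let us count the bits of these functions that~\eqref{eq:match} prescribes.

Each pair $(j,d)$ with $j\in J\setminus J_d$ prescribes the $L$ bits of $H_j(\beta_{j,d})$, and different such pairs prescribe different bits.
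Now fix $d$.
For $j\in J_d$ choose $\sigma_j\in\calL_{j,d}$ with $\rho_{e_d,x_{B_j}}(\alpha_{j,d})=\kappa_{e_d}[\sigma_j]$.
Claim~\ref{claim:prefixes} applies to $J_d$ and these transcripts.
Distinct $i$-prefixes have distinct fingerprints, so~\eqref{eq:match} prescribes $H_{I,d}$ at no fewer than $D_I$ arguments.
This gives at least $\sum_I|I|D_I\geq L|J_d|$ bits.
In total at least
\[
\sum_{d\in[L]}\bigl(L|J\setminus J_d|+L|J_d|\bigr)=\epsilon hL^2
\]
bits are prescribed, so~\eqref{eq:match} has conditional probability at most $2^{-\epsilon hL^2}$.

Altogether, the cards of one trial at the levels in $J$ are all mixed with probability at most
\[
(hL+hL^2+wh^2L)\eta+2^{-\epsilon hL^2}\leq2^{1-\epsilon hL^2}\leq2^{-3\epsilon hL^2/4}.
\]
The $\nu$ trials are independent, and $3\epsilon hL^2\nu/4\geq3\log n$.
\end{proof}

So a vertex with many calm levels almost surely holds a card that is not yet mixed in its class.
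This can happen only a limited number of times for each card, which keeps the classes small.

\begin{claim}\label{claim:small}
With probability at least $1-2/n$, every class has at most $\Lambda K'$ vertices.
\end{claim}

\begin{proof}
Each of the following properties fails with probability at most $1/n$.
\begin{enumerate}
\item Whenever at least $\epsilon h$ levels are calm for $c$ and $v$, the vertex $v$ is dealt, at one of the first $\epsilon h$ of them, a card that is not yet mixed in $c$.
\item As soon as $K'$ tagged vertices of a class hold a card, it is mixed in that class.
\end{enumerate}
For (i), use Claim~\ref{claim:escape} and a union bound over the $n^2$ pairs $(c,v)$.
For (ii), fix $c$, a card and a tag.
The tag of a vertex is drawn after its cards and its class are known.
So the probability that $c$ acquires $K'$ holders of the card, and the first $K'$ all miss the tag, is at most $(1-1/(Kt))^{K'}\leq n^{-5}$.
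There are at most $n\cdot nP\cdot Kt\leq n^4$ such triples.

Assume (i) and (ii), and fix a class $c$.
Let $B$ be a block of level $j\leq h$.
In a fixed slot of $B$, the cards of all vertices of $B$ are drawn from the same distribution.
The sets of cards that become mixed in $c$ during different children of $B$ are disjoint, so at most $1/\eta$ of these sets have probability greater than $\eta$.
As $B$ has $L\nu$ slots, at most $L\nu/\eta$ of its children contain a vertex $v$ such that level $j$ is not calm for $c$ and $v$.

For a vertex $v$ of $c$, let $J$ consist of the first $\epsilon h$ calm levels, or of all of them if there are fewer.
Put $j^*=\max J$ if $|J|=\epsilon h$, and $j^*=h$ otherwise.
We count the vertices with a given set $J$, of which there are at most $2^h$.
Choose the blocks $B_2,\ldots,B_{j^*+1}$ of $v$ one after another.
Given $B_j$ with $j\leq j^*$, there are $R$ choices for $B_{j+1}$ if $j\in J$.
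If $j\notin J$, then level $j$ is not calm, and there are at most $L\nu/\eta$ choices.
This makes at most $R^{\epsilon h}(L\nu/\eta)^h=n^\epsilon(L\nu/\eta)^h$ choices in total.

If $|J|<\epsilon h$, we have determined $B_{h+1}=\set{v}$.
Otherwise, by (i) and (ii), $v$ is among the first $K'$ holders in $c$ of some card of $B_1,\ldots,B_{j^*}$.
This leaves at most $hPK'$ possibilities.
Multiplying the bounds gives $\Lambda K'$.
\end{proof}

It remains to compare the number of classes with the number of colors.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an outcome of Strategy~\ref{strategy} in which every class has at most $\Lambda K'$ vertices.
The algorithm is deterministic, so it produces the same coloring whenever it is given this graph in this order.
By Claim~\ref{claim:legal}, the graph is triangle-free and has chromatic number $O(n^\epsilon)$.

Each vertex holds $hL\nu$ cards, and a card mixed in a class has at least $Kt$ holders in it.
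So the number of cards mixed in one class is at most
\[
\frac{\Lambda K'\,hL\nu}{Kt}\leq6\Lambda hL\nu\ln n\leq\frac{K}{2\ell}.
\]
Each of them causes at most $\ell$ indices to be recorded.
Thus the number of recorded indices is at most $K/2$ times the number of classes.
Each closed class $c$ has $K$ recorded indices in $Z_c$, and these sets are disjoint.
Hence at least half of the classes are open at the end.
A closed class stays closed, so no two open classes have the same color.
The number of colors is therefore at least
\[
\frac{n}{2\Lambda K'}\geq n^{1-5\epsilon-o(1)}.
\]

For a general $n$, play on the first $\lfloor n^{1/h}\rfloor^h\geq n/2^h$ vertices and leave the others isolated.
Since $\epsilon$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:deg}]
By~\cite[Theorem~1.5]{BFSSZ} we have $f(d)\geq e^{\Omega(d)}$.
By~\cite[Proposition~1.3]{BFSSZ}, if $d\geq2$ and $n$ is the least integer with $g(n)\geq d+1$, then $f(d)\leq(d^n-1)/(d-1)$.
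Theorem~\ref{thm:main} gives $n\leq d^{1+o(1)}$.
\end{proof}

\end{document}
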